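\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{saynum}[thm]{}
\newtheorem{rem}[thm]{Remark}

\begin{document}
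\title[Stable pairs over the integers]{Boundedness and limits of stable pairs in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{saynum}
In \cite{Al96} Alexeev constructed complete moduli of stable pairs $(X,B)$ in characteristic $0$, assuming the log Minimal Model Program and a Boundedness Conjecture. We extend two steps of that construction, finiteness of type and existence of limits, to positive and mixed characteristic. The dimension $n$ is arbitrary throughout.

The main result is unconditional. Let $(X,B)$ be a stable pair in characteristic $p$ with $N(K+B)$ Cartier and $(K+B)^n\le C$. We show that a multiple of $K+B$, depending only on $n,N,C$ and not on $p$, is very ample on the $F$-pure locus of the pair (Theorem \ref{thm:main}). This proves part (ii) of the Boundedness Conjecture \cite[2.3]{Al96} for all $F$-pure stable pairs, normal or not. It gives Matsusaka's Big Theorem in every characteristic (Corollary \ref{cor:mats}). It also implies that log smooth stable pairs of given dimension and volume have a separated coarse moduli space of finite type over $\bZ$ (Theorem \ref{thm:moduli}). The proof uses no Minimal Model Program, and resolution of singularities only for surfaces.
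\end{saynum}

\begin{saynum}
Completeness is obtained in \cite[2.10]{Al96} from the Semistable Reduction Theorem, which is why that step is confined to characteristic $0$. We find a replacement which works over a discrete valuation ring of any positive residue characteristic. If the log canonical models of a normal stable pair over finite extensions of the ring exist and have bounded level, then from some extension on they have reduced central fiber and commute with base change (Theorem \ref{thm:limits}). The extension may be wild. It is found by minimizing a piecewise linear height.
\end{saynum}

\begin{saynum}
In characteristic $0$ the moduli theory is now complete, see \cite{HMX,Ko23}, and boundedness of polarized manifolds is due to Matsusaka and Koll\'ar \cite{Ma,KoM}. In characteristic $p$, boundedness is known for polarized surfaces \cite{Ko85,DF} and for stable surface pairs \cite{Al94,HK}. We know of no earlier proof in arbitrary dimension, even for smooth varieties with ample $K$. Limits of stable surfaces were constructed for $p$ large compared to the volume, see \cite{BMP,Ch}. In \cite{ABP} properness over $\bZ[1/30]$ is deduced from a conjectural locally stable reduction.

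We do not obtain a complete moduli space over $\bZ$. We do not bound the level $N$ in terms of the volume, we do not embed the points that are not $F$-pure, and we do not construct log canonical models.
\end{saynum}

\begin{saynum}
Several ideas are borrowed. The passage from Seshadri constants to sections by Frobenius is due to Musta\c t\u a and Schwede \cite{MS}. The search for a gap among base loci is that of Ein, K\"uchle and Lazarsfeld \cite{EKL}. Lemma \ref{lem:siu} and the induction on base loci are modeled on Siu \cite{Siu}. The weights in section \ref{sec:limits} are those of Musta\c t\u a and Nicaise \cite{MN}, and the principle that the stable limit minimizes a height appears in Wang and Xu \cite{WX}.
\end{saynum}

\section{Definitions for singularities and Seshadri constants}

Unless stated otherwise, $k$ is an algebraically closed field of characteristic $p>0$, points are closed, and curves are integral. We write $q=p^e$.

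\begin{defn}
A {\em pair} $(X,B)$ consists of a reduced projective $k$-scheme $X$ of pure dimension $n\ge1$, which is $S_2$ and Gorenstein in codimension $1$, and an effective $\bQ$-divisor $B$. Divisors are not allowed to have components in the singular locus of $X$.

The pair is {\em $F$-pure} at $x$ if for some $e>0$ the map
$$\cO_X\to F^e_*\cO_X(\lceil (q-1)B\rceil)$$
splits at $x$. Such a splitting extends to a neighborhood of $x$, and by iteration it exists for all multiples of $e$.

A {\em stable pair of level $N$} is a connected semi log canonical pair with reduced $B=\sum B_j$ such that $N(K+B)$ is Cartier and ample. Its {\em volume} is $(K+B)^n$.
\end{defn}

\begin{rem}
This condition is often called sharp $F$-purity. It is the Frobenius analog of being semi log canonical. Pairs with normal crossings and normal toric varieties with their reduced boundary satisfy it.
\end{rem}

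\begin{defn}
For an ample Cartier divisor $L$ on $X$ put
$$\mu(x)=\sup_{C\ni x}\frac{\mult_xC}{L\cdot C},$$
the supremum being over curves. This is the inverse of the Seshadri constant. For irreducible $X$ let $\mu(X,L)$ be the infimum of $\mu(x)$ over smooth points.
\end{defn}

A rational number $a$ exceeds $\mu(x)$ exactly when $aL-E$ is ample on the blowup of $x$. Ampleness is open in families. So for $a>\mu(X,L)$ the inequality $\mu(x)<a$ holds on a dense open set.

The next lemma is the argument of \cite{MS}, adapted to singular points.

\begin{lem}\label{lem:frob}
Let $(X,B)$ be a pair which is $F$-pure at points $x,y$, possibly equal. Let $G$ be an integral divisor, Cartier at $x$ and $y$. Assume that
$$G-K_X-B\sim_{\bQ}tL+P,\qquad t>2n\max(\mu(x),\mu(y)),$$
where $P$ is $\bQ$-Cartier and nef. Then $H^0(X,G)\to\cO(G)/\fm_x\fm_y\cO(G)$ is surjective.
\end{lem}

\begin{proof}
Put $I=\fm_x\fm_y$ and $\mu=\max(\mu(x),\mu(y))$. Choose reductions $\fa_x\subset\fm_x$ and $\fa_y\subset\fm_y$, locally generated by $n$ elements, and let $\fa=\fa_x\fa_y$. Then $\fa^{nq}\subset I^{[q]}$.

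Let $\pi$ be the blowup of $\fa$, with exceptional Cartier divisor $E$. The degree of $E$ on the strict transform of a curve $C$ is $\mult_xC+\mult_yC$. Hence $a\pi^*L-E$ is ample for $a>2\mu$. For a coherent sheaf $\cG$, let $\cG'$ be the sheaf on the blowup defined by $\oplus\fa^j\cG$. Then $R\pi_*\cG'(-jE)=\fa^j\cG$ for $j\gg0$. Fix $a$ with $2\mu<a<t/n$. Fujita's vanishing theorem \cite{Fu}, which says that Serre vanishing is uniform under nef twists, gives
\begin{equation}\label{eq:fujita}
H^1\big(X,\fa^j\cG\otimes\cO(lL+P')\big)=0
\end{equation}
for all $j\gg0$, all $l\ge aj$ and all nef Cartier divisors $P'$.

By duality, evaluation at $1$ defines a map
$$F^e_*\cH\to\cO(G),\qquad \cH=\cO\big(G+\lfloor(q-1)(G-K_X-B)\rfloor\big).$$
For sufficiently divisible $e$ it is surjective at $x$ and $y$. It sends $I^{[q]}\cH$ into $I\cO(G)$. As $e$ varies, $\cH=\cG\otimes\cO(lL+P')$, where $\cG$ runs over a finite set, $P'$ is nef, and $l/q\to t$. By \eqref{eq:fujita} with $j=nq$, the map $H^0(\cH)\to\cH/I^{[q]}\cH$ is surjective for large $e$. The lemma follows.
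\end{proof}

\section{Seshadri constants at a general point}

In this section $X$ is a normal irreducible projective variety of dimension $n$ and $L$ is an ample Cartier divisor. Nothing else is required of the singularities.

\begin{saynum}\label{say:pairing}
Let $n\ge2$. Choose $r$ with $rL$ very ample. Let $\Sigma$ be the intersection of $n-2$ generic members of $|rL|$, a normal surface over a purely transcendental extension of $k$. Let $\sigma:\tilde\Sigma\to\Sigma$ be its minimal resolution. Using Mumford's pullback, put for Weil divisors $D,D'$ on $X$
$$\langle D,D'\rangle=r^{2-n}\,\sigma^*(D|_\Sigma)\cdot\sigma^*(D'|_\Sigma).$$
Then $\langle L,D\rangle=L^{n-1}\cdot D$. For a prime divisor $E$ with normalization $E^\nu$ we have:
\begin{enumerate}
\item $\langle D,E\rangle\ge0$ if $D$ is effective and does not contain $E$.
\item If $H^0(D)/H^0(D-E)\ne0$, the moving part $H$ of the linear system which this space defines on $E^\nu$ satisfies $H\cdot L^{n-2}\le\langle D,E\rangle$.
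\item $\langle E,E\rangle\le\langle L,E\rangle^2/L^n$.
\item $K_{E^\nu}\cdot L^{n-2}\le\langle K_X+E,E\rangle$.
\end{enumerate}
Indeed, let $\tilde E\subset\tilde\Sigma$ be the strict transform of $E|_\Sigma$. Pullbacks of effective divisors are effective, and restricting them to $\tilde E$ gives (i) and (ii). Statement (iii) is the Hodge index theorem. For (iv), the divisors $\sigma^*K_\Sigma-K_{\tilde\Sigma}$ and $\sigma^*(E|_\Sigma)-\tilde E$ are effective and exceptional. Thus $\deg\omega_{\tilde E}\le\sigma^*(K_\Sigma+E|_\Sigma)\cdot\tilde E$. The normalization of $\tilde E$ is the generic complete intersection curve in $E^\nu$, and its canonical degree is at most $\deg\omega_{\tilde E}$. Adjunction for this curve and for $\Sigma$ now gives (iv).
\end{saynum}

\begin{saynum}
By the theorem of Miyaoka and Mori \cite{MM}, if a curve $C$ in the smooth locus of $X$ has $K_X\cdot C<0$, then $X$ contains a rational curve of $L$-degree at most $2n(L\cdot C)/(-K_X\cdot C)$. That degree is at least $1$. Taking for $C$ a complete intersection, we get
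\begin{equation}\label{eq:mm}
K_X\cdot L^{n-1}\ge-2nL^n.
\end{equation}
\end{saynum}

\begin{lem}\label{lem:nef}
Let $n\ge2$, $t\ge2n$ and $G\in|K_X+tL|$. Then $\langle G,E\rangle\ge0$ for every prime divisor $E$.
\end{lem}

\begin{proof}
Otherwise, by \ref{say:pairing}(i), $E$ is a component of $G$ and $\langle E,E\rangle<0$. By \ref{say:pairing}(iv),
$$K_{E^\nu}\cdot L^{n-2}<\langle K_X,E\rangle<-t\,L^{n-1}\cdot E.$$
This contradicts \eqref{eq:mm} for $E^\nu$.
\end{proof}

\begin{lem}\label{lem:siu}
In the same situation, $\lambda L-G$ is $\bQ$-linearly equivalent to an effective divisor for every integer $\lambda>n!\,\langle L,G\rangle/L^n$.
\end{lem}

\begin{proof}
Go from $0$ to $lG$ by adding one prime divisor $E$ at a time, through divisors $\Gamma=jG+G'$ with $0\le G'\le G$. We estimate
$$\delta=h^0(l\lambda L-\Gamma)-h^0(l\lambda L-\Gamma-E).$$
If $\delta>0$, let $H$ be the moving part from \ref{say:pairing}(ii), made base point free on a normal blowup of $E^\nu$. By Lemma \ref{lem:nef}, $H\cdot L^{n-2}\le l\lambda\langle L,E\rangle+O(1)$, uniformly in $\Gamma$.

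Fix a very ample divisor $A$ on $E^\nu$. Then $H+A$ is big and base point free, so $\delta\le h^0(H+A)\le(H+A)^{n-1}+n-1$. By the Khovanskii--Teissier inequality,
$$(H+A)^{n-1}\le\frac{((H+A)\cdot L^{n-2})^{n-1}}{\langle L,E\rangle^{n-2}}\le(l\lambda)^{n-1}\langle L,E\rangle+O(l^{n-2}).$$
Summing over all steps gives
$$h^0(l(\lambda L-G))\ge l^n\lambda^{n-1}\big(\lambda L^n/n!-\langle L,G\rangle\big)-O(l^{n-1}),$$
which is positive for large $l$.
\end{proof}

The proof in \cite{EKL} differentiates with respect to the moving point, which requires characteristic $0$. We differentiate on $X$ itself and keep track of the poles that appear.

\begin{lem}\label{lem:diff}
Let $M$ be an effective Cartier divisor, and regard $H^0(lM)$ as a space of rational functions. Let $z_1,\dots,z_n\in H^0(M)$ be a separating transcendence basis, with Hasse derivatives $\partial^{(\alpha)}$. Then
$$J=\Div(dz_1\wedge\dots\wedge dz_n)+2nM$$
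is effective, and $\partial^{(\alpha)}H^0(lM)\subset H^0(lM+2|\alpha|J)$.
\end{lem}

\begin{proof}
Let $\cO$ be the local ring of a prime divisor. Let $b\in\cO$ be an equation of $M$ and let $u_1,\dots,u_n\in\cO$ be \'etale coordinates. Consider the Taylor homomorphism
$$T:k(X)\to k(X)[[\xi_1,\dots,\xi_n]],\qquad u_i\mapsto u_i+b\xi_i.$$
It maps $\cO$ into $\cO[[\xi]]$, and $T(b)/b$ is a unit of $\cO[[\xi]]$. Hence $T(f)\in b^{-l}\cO[[\xi]]$ for $f\in H^0(lM)$.

Put $\zeta_i=T(z_i)-z_i$. Then $b\zeta=A\xi+Q(\xi)$, where $A=b^2(\partial z_i/\partial u_j)$ has entries in $\cO$, and $Q$ has coefficients in $\cO$ and order at least $2$. The element $\delta=\det A\in\cO$ is an equation of $J$. Substitute $\xi=\delta\xi'$ and multiply by the adjugate matrix $A^*$:
$$\delta^{-2}A^*b\zeta=\xi'+\delta^{-2}A^*Q(\delta\xi').$$
The right side is an invertible change of variables over $\cO$. Therefore $\xi_i\in\cO[[\delta^{-2}\zeta]]$. Since $T(f)=\sum\partial^{(\alpha)}f\cdot\zeta^\alpha$, we get $\partial^{(\alpha)}f\in b^{-l}\delta^{-2|\alpha|}\cO$.
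\end{proof}

\begin{thm}\label{thm:seshadri}
There is an increasing sequence of positive integers $c_n$, independent of $k$, with the following property. If $\tau$ is a positive integer and $K_X\cdot L^{n-1}\le\tau L^n$, then $\mu(X,L)\le\max(\tau,c_n)$.
\end{thm}

\begin{proof}
For curves $\mu(X,L)\le1$. So let $n\ge2$, and assume that $\mu=\mu(X,L)\ge\tau$. We will bound $\mu$ in terms of $n$. Put
$$t=\lfloor2n\mu\rfloor+1,\qquad\lambda=n!(\tau+t)+1,\qquad a_0=(2n+4)\,n!.$$
Then $\mu<\lambda<a_0\mu$.

By Lemma \ref{lem:frob} at a general point, $|K_X+tL|\ne\emptyset$. By Lemma \ref{lem:siu}, $\lambda L-K_X\sim_\bQ tL+\Gamma$ with $\Gamma\ge0$. Lemma \ref{lem:frob} for the pair $(X,\Gamma)$ now shows that $|\lambda L|$ separates tangent vectors at a general point. So Lemma \ref{lem:diff} applies to some $M\in|\lambda L|$. As $J\sim K_X+2nM$, there is a $\bQ$-divisor $J'\ge2J$ with $J'\sim_\bQ(4n+2)M$. Let $U$ be the set of smooth points outside $M\cup J'$. The $z_i$ are \'etale coordinates on $U$. Fix $x\in U$.

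For $a>0$ let $Z_a$ be the intersection of the supports of all effective $D\sim_\bQ M$ with $\mult_xD\ge a$. If there is no such $D$, put $Z_a=X$. These closed sets increase with $a$. Since $\mu(x)\ge\mu>\lambda/a_0$, some curve $C$ satisfies $M\cdot C<a_0\mult_xC$. Hence $x\in C\subset Z_{a_0}$.

Define $a_{j+1}=(4n+3)a_j+1$. We claim that for effective $D\sim_\bQ M$,
\begin{equation}\label{eq:gap}
\mult_xD\ge a_{j+1},\quad y\in Z_{a_j}\cap U\quad\Longrightarrow\quad\mult_yD>1.
\end{equation}
Write $lD=lM+\Div f$ and suppose that $s=\mult_yD\le1$. There is $\alpha$ with $|\alpha|=ls$ and $\partial^{(\alpha)}f(y)\ne0$. By Lemma \ref{lem:diff} the divisor
$$D'=\frac{\Div(\partial^{(\alpha)}f)+lM+lsJ'}{l(1+(4n+2)s)}\sim_\bQ M$$
is effective. It misses $y$, while $\mult_xD'\ge(a_{j+1}-1)/(4n+3)=a_j$. This contradicts $y\in Z_{a_j}$ and proves \eqref{eq:gap}.

Choose irreducible components $V_j$ of $Z_{a_j}$ with $C\subset V_0\subset\dots\subset V_n$. For some $j<n$ we have $V_j=V_{j+1}$. Call this variety $V$, and put $d=\dim V\ge1$ and $a=a_{j+1}$. We will show that $\lambda\le a^n$, so that $\mu\le a_n^n$.

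This is clear if $M^n\le a^n$. Otherwise, by counting jets, $M-aE_x$ has volume at least $M^n-a^n>0$ on the blowup of $x$. In particular $d<n$. For divisible $l$, the base ideal $\mathfrak b$ of $H^0(\cO(lM)\otimes\fm_x^{la})$ defines the set $Z_a$. On its normalized blowup write $lM=P+\Phi$, with $P$ base point free and $\mathfrak b\cO=\cO(-\Phi)$. In the regular local ring $\cO_{X,V}$ the ideal $\mathfrak b$ is $\fm_V$-primary, and by \eqref{eq:gap} it lies in $\fm_V^l$. So its Samuel multiplicity $e_V(\mathfrak b)$ is at least $l^{n-d}$. Since $M$ and $P$ are nef,
$$(lM)^n-P^n\ge\Phi\cdot P^{n-d-1}\cdot(lM)^d\ge e_V(\mathfrak b)\,(lM)^d\cdot V\ge l^n\lambda^d.$$
In the middle inequality we kept only the components of $\Phi$ that dominate $V$. By Fujita approximation, valid in any characteristic \cite{Ta,LM}, $P^n/l^n$ tends to the volume of $M-aE_x$ as $l$ becomes divisible. Hence $\lambda^d\le a^n$.
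\end{proof}

Put $\|X,L\|=\max(L^n,K_X\cdot L^{n-1})$. Theorem \ref{thm:seshadri} gives $\mu(X,L)\le c_n\|X,L\|$. A bound on this number is inherited by divisors, which makes induction possible.

\begin{cor}\label{cor:divisor}
If $n\ge2$ and $E$ is a component of a divisor $D\in|mL|$, then
$$\|E^\nu,L\|\le(4nc_n+3)\,m^2\,\|X,L\|.$$
\end{cor}

\begin{proof}
Write $c=\|X,L\|$. Clearly $L^{n-1}\cdot E\le mL^n$, and so $\langle E,E\rangle\le m^2c$ by \ref{say:pairing}(iii). The least $\tau$ allowed in Theorem \ref{thm:seshadri} has $\tau L^n\le2c$. For $t=2nc_n\tau+1$ there is a divisor $G\in|K_X+tL|$, by Lemma \ref{lem:frob}. Applying Lemma \ref{lem:nef} to the components of $D$, we get
$$\langle K_X,E\rangle\le\langle G,E\rangle\le\langle G,D\rangle=m(K_X+tL)\cdot L^{n-1}\le(4nc_n+2)mc.$$
Now use \ref{say:pairing}(iv).
\end{proof}

\section{Boundedness and moduli of stable pairs}

\begin{saynum}\label{say:setup}
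Let $(X,B)$ be a pair of dimension $n$ with $K_X+B$ $\bQ$-Cartier. Let $L$ be an ample Cartier divisor such that
$$L-(K_X+B)\ \text{ is nef},\qquad L^n\le c.$$
For a stable pair of level $N$ one takes $L=N(K+B)$. On a component $X_0$ of the normalization, the pullback of $K_X+B$ is $K_{X_0}$ plus an effective divisor. Therefore
\begin{equation}\label{eq:start}
K_{X_0}\cdot L^{n-1}\le L^n\cdot X_0\le c.
\end{equation}
\end{saynum}

\begin{lem}\label{lem:base}
There is a number $\beta=\beta(n,c,m)$ with the following property. Let $W\subset H^0(X,mL)$ be a subspace, possibly zero, and let $Y$ be an irreducible component of positive dimension of its base locus. Then $\mu(y)\le\beta$ for a general point $y\in Y$.
\end{lem}

\begin{proof}
We construct normal varieties $X_j$ of dimension $n-j$ and finite morphisms $X_j\to X$ whose images contain $Y$. Start with a suitable component $X_0$ of the normalization. If $\dim X_j>\dim Y$, the image of $X_j$ is not contained in the base locus. So some $s\in W$ defines a divisor on $X_j$. This divisor contains the preimage of $Y$. Let $X_{j+1}$ be the normalization of one of its components whose image contains $Y$.

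We end with a finite surjection $f:Y'\to Y$. By \eqref{eq:start} and Corollary \ref{cor:divisor},
$$\|Y',L\|\le c':=\big((4nc_n+3)m^2\big)^nc.$$
In particular $\deg f\le c'$. A general $y\in Y$ lies on no other component of the base locus, $f$ is flat over $y$, and every $y'\in f^{-1}(y)$ has $\mu(y')\le2c_nc'$ on $Y'$.

Let $C$ be a curve through $y$. If $C\not\subset Y$, some $s\in W$ vanishes at $y$ but not on $C$. Then $\mult_yC\le mL\cdot C$.

If $C\subset Y$, choose a curve $C'\subset Y'$ above it. Let $\delta_{y'}$ be the length of the fiber $f^{-1}(y)$ at $y'$. Then $\sum\delta_{y'}=\deg f$ and $\fm_{y'}^{\delta_{y'}}\subset\fm_y\cO_{Y',y'}$. Hence
$$\deg(C'/C)\mult_yC\le\sum_{y'}\delta_{y'}\mult_{y'}C'\le2c_nc'^2\deg(C'/C)\,L\cdot C.$$
So $\beta=2c_nc'^2$, which exceeds $m$, works in both cases.
\end{proof}

\begin{thm}\label{thm:main}
In the situation of \ref{say:setup} the following hold.
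\begin{enumerate}
\item For $m>2nc_n+1$ the map given by $|mL|$ is birational onto its image.
\item There is an integer $m_0=m_0(n,c)$, independent of $k$ and $p$, such that for all $m\ge m_0$ the system $|mL|$ is free and separates points and tangent vectors on the $F$-pure locus of $(X,B)$. In particular, $mL$ is very ample if $(X,B)$ is $F$-pure.
\end{enumerate}
For fixed $n$ the number $m_0$ is bounded by a polynomial in $c$.
\end{thm}

\begin{proof}
We use Lemma \ref{lem:frob} with $G=mL$ and $t=m-1$. By \eqref{eq:start}, Theorem \ref{thm:seshadri} applies with $\tau=1$ to each component of the normalization. Taking general points $x,y$ gives (i).

For (ii), let $x$ be an $F$-pure point. Let $\mathrm{Bs}_m$ be the base locus of $H^0(\cO(mL)\otimes\fm_x)$. Put $m_1=1$, and let $m_{j+1}$ be the least multiple of $m_j$ greater than $2n\beta(n,c,m_j)+1$. Then $\mathrm{Bs}_{m_{j+1}}\subset\mathrm{Bs}_{m_j}$.

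Let $Y\ni x$ be a component of $\mathrm{Bs}_{m_j}$ of positive dimension. Its general points are $F$-pure, since $x$ is. By Lemmas \ref{lem:base} and \ref{lem:frob}, the system $|m_{j+1}L|$ separates two general points of $Y$. So two of its sections are linearly independent on $Y$, and some combination of them vanishes at $x$ but not on $Y$. Thus $Y\not\subset\mathrm{Bs}_{m_{j+1}}$.

The dimension at $x$ therefore drops at each step until it is zero, and $x$ is isolated in $\mathrm{Bs}_{m_{n+1}}$. For every curve $C\ni x$ there is then a member of $|m_{n+1}L|$ passing through $x$ and not containing $C$. Hence $\mu(x)\le m_{n+1}$ at every $F$-pure point. Lemma \ref{lem:frob} gives (ii) with $m_0=2nm_{n+1}+2$. All the bounds used are polynomial.
\end{proof}

We recall that reduced equidimensional subschemes of bounded degree in a fixed projective space, over all algebraically closed fields, have finitely many Hilbert polynomials \cite{Gr}. They are thus fibers of one flat projective family of finite type over $\bZ$.

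\begin{cor}\label{cor:bounded}
Fix $n,N,C$. There is a flat projective family $(X;B_1,B_2,\dots)$ over a scheme of finite type over $\bZ$ whose geometric fibers include all $F$-pure stable pairs of dimension $n$, level $N$ and volume at most $C$, in all positive characteristics.
\end{cor}

\begin{proof}
Take $L=N(K+B)$ and $c=N^nC$. The very ample divisor $m_0L$ has bounded degree. The number of components of $X$ is at most $c$, so $h^0(m_0L)\le m_0^nc+nc$. By \eqref{eq:mm} on the normalization, $B\cdot L^{n-1}\le(2n+1)c$. This bounds the number and the degrees of the $B_j$.
\end{proof}

\begin{cor}[Matsusaka's Big Theorem]\label{cor:mats}
There is a positive integer $m=m(n,c)$ with the following property. Let $X$ be a smooth projective $n$-fold over an algebraically closed field of any characteristic, and let $L$ be an ample divisor with $L^n\le c$ and $K_X\cdot L^{n-1}\le c$. Then $mL$ is very ample.
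\end{cor}

\begin{proof}
Characteristic $0$ is covered by \cite{Ma,KoM}. In characteristic $p$ the divisor $A=K_X+(n+2)L$ is ample, by Mori's cone theorem for smooth varieties. The Khovanskii--Teissier inequality bounds $(2A+L)^n$. Theorem \ref{thm:main} applies to $A$ and to $A+L$, with $B=0$. So for a bounded $r$, the divisors $rA$ and $r(A+L)$ embed $X$ with bounded degree in a fixed product of two projective spaces.

In the resulting family of finite type over $\bZ$, the sheaf $\cO(-1,1)$ restricts to $\cO(rL)$. It is relatively ample over an open subset of the base containing all our varieties. That subset is quasicompact, so a fixed power is relatively very ample there.
\end{proof}

\begin{defn}
A {\em log smooth stable pair} over a scheme $S$ is a smooth projective morphism $X\to S$ with connected geometric fibers, together with divisors $B_1,\dots,B_r$ smooth over $S$, such that $B=\sum B_j$ has relative simple normal crossings and $K_{X/S}+B$ is relatively ample. The case $B=0$ is allowed.
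\end{defn}

\begin{thm}\label{thm:moduli}
For all $n,r,C$, log smooth stable pairs of dimension $n$ and volume $C$ form an algebraic stack of finite type over $\bZ$ with finite diagonal. It has a coarse moduli space, which is a separated algebraic space of finite type over $\bZ$.
\end{thm}

\begin{proof}
In characteristic $p$ these pairs are $F$-pure of level $1$, so $m_0(K+B)$ is very ample. The same holds in characteristic $0$: spread the pair out so that $H^0(m_0(K+B))$ commutes with base change, and reduce modulo a prime. Hence all our pairs occur in one family of finite type over $\bZ$, which we may shrink to the open set of log smooth stable fibers. A fixed multiple $m(K+B)$ is then very ample, has no higher cohomology, and has one of finitely many Hilbert polynomials. As in \cite[\S2]{Al96}, for each of them the pairs embedded by $|m(K+B)|$ form a locally closed subscheme of a product of Hilbert schemes of finite type. The stack is the union of the quotients of these subschemes by $PGL$, and its diagonal is affine.

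Consider two families over a discrete valuation ring with the same generic fiber. For each of them $(X,B+X_0)$ has normal crossings, so it is log canonical. A section of $d(K+B)$ on one family is therefore regular along the central fiber of the other, because that fiber has multiplicity $1$. So the two rings $\oplus_dH^0(d(K+B))$ coincide, and so do their $\operatorname{Proj}$'s, as in \cite[2.9]{Al96}. Thus the diagonal is proper, hence finite. The coarse space exists by the theorem of Keel and Mori \cite{KM}.
\end{proof}

\section{Limits of stable pairs}\label{sec:limits}

\begin{saynum}\label{say:dvr}
Let $R$ be a complete discrete valuation ring with residue field $k$. From now on $F$ denotes its fraction field, which may have either characteristic. Let $\nu$ be the valuation of $\bar F$ with $\nu(F^*)=\bZ$. A finite extension $F'$ has ring of integers $R'$, uniformizer $\pi'$ and ramification index $e$.

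Let $(X,B)$ be a pair over $F$ whose base change to $\bar F$ is a normal stable pair of dimension $n$ and volume $v$. We assume that this base change has a projective log resolution. This is automatic if $F$ has characteristic $0$ or the pair is log smooth. Enlarging $F$, we take the resolution and its boundary components to be defined over $F$.
\end{saynum}

\begin{defn}
A {\em log canonical model} over $F'$ is a normal flat projective $R'$-scheme $\cX$ with generic fiber $X_{F'}$ such that $(\cX,\cB+S)$ is log canonical and $D=K_{\cX/R'}+\cB+S$ is ample. Here $\cB$ is the closure of $B$, the central fiber is $\cX_0=\sum m_iS_i$, and $S=\sum S_i$.

By adjunction $D$ restricts to $D_i=K_{S_i^\nu}+\Delta_i$ on the normalization of $S_i$, with $\Delta_i\ge0$. We say that the model has {\em fiber level $N$} if every $ND_i$ is Cartier. This is so, for instance, when $ND$ is Cartier.
\end{defn}

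\begin{thm}\label{thm:limits}
For $(X,B)$ as in \ref{say:dvr} the following are equivalent.
\begin{enumerate}
\item Over all sufficiently large finite extensions $F'$ a log canonical model exists and has a fiber level $N$ independent of $F'$.
\item Over some finite extension $F_0$ there is a log canonical model with reduced central fiber, whose base change to every finite extension of $F_0$ is again a log canonical model.
\end{enumerate}
\end{thm}

\begin{rem}
The existence of the models is predicted by log resolution and the Minimal Model Program, see \cite[2.11]{Al96}. The bound on $N$ is predicted by boundedness in dimension $n$ over $k$. Indeed, the coefficients of the $\Delta_i$ lie in a fixed set with the descending chain condition, and $\sum m_iD_i^n=v$. The descending chain condition for volumes would leave finitely many values for $D_i^n$, and boundedness for each value would give $N$. For $n=2$ these two statements are theorems \cite{Al94,HK}.

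One cannot add to (ii) that the central fiber is $S_2$, in view of Koll\'ar's examples \cite{Ko22}.
\end{rem}

It is clear that (ii) implies (i). For the rest of the section we assume (i). We enlarge $F$ and $N$ so that (i) holds for every $F'$ and $N(K_X+B)$ is Cartier.

\begin{saynum}
For $l$ divisible by $N$ put $V_l=H^0(X,l(K_X+B))$, a space of rational $l$-canonical forms. A {\em vertical divisor} $E$ over $F'$ is a component of the central fiber of a normal flat $R'$-scheme of finite type with function field $F'(X)$. Let $\cO_E$ be its local ring and $m_E=\ord_E\pi'$. For $s\in V_l\otimes F'$ define
$$w_E(s)=\frac{\ord_Es+l(1-m_E)}{e\,m_E},\qquad w_{F'}(s)=\inf_Ew_E(s),$$
where the order is measured in $\omega_{\cO_E/R'}^{\otimes l}$.

The infimum is attained at one of the $S_i$. To see this, note that
\begin{equation}\label{eq:div}
\Div s+l(\cB+S-\cX_0)-a\cX_0
\end{equation}
is an effective $\bQ$-Cartier divisor for rational $a\le e\min_iw_{S_i}(s)$. Pull it back to a model containing $E$. Since $(\cX,\cB+S)$ is log canonical, we get $ew_E(s)\ge a$.

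Thus $w_{F'}$ is a norm, written additively, and $\Lambda=\{w_{F'}\ge0\}$ is an $R'$-lattice. For large $l$, let $\cY$ be the closure of $X_{F'}$ in $\bP(\Lambda)$.
\end{saynum}

\begin{lem}\label{lem:l}
There is an $l$, independent of $F'$, such that:
\begin{enumerate}
\item The map $\cX\dashrightarrow\cY$ is a local isomorphism at the generic point of each $S_i$. The images $Z_i$ of the $S_i$ are exactly the components of $\cY_0$ of degree at least $l^n/(2N^n)$.
\item If $\cX_0$ is not reduced, then $w_{F'}$ takes a finite value outside $\frac1e\bZ$.
\end{enumerate}
\end{lem}

\begin{proof}
All implied constants will be independent of $F'$. Put $v_i=D_i^n$. Then $v_i\ge N^{-n}$ and $\sum m_iv_i=v$, so $\sum m_i$ is bounded.

Apply Theorem \ref{thm:seshadri} to $(S_i^\nu,ND_i)$ with $\tau=1$. We get a smooth point $x_i$ where the Seshadri constant of $D_i$ is at least $\epsilon=1/(2Nc_n)$. Intersecting with $(D_i-\epsilon E_{x_i})^{n-1}$ on the blowup shows that every effective $\Gamma\sim_\bQ D_i$ has $\mult_{x_i}\Gamma\le\rho:=v/\epsilon^{n-1}$. Consider the valuation given by the lowest monomial at $x_i$ in the graded lexicographic order. The closure of the set of values of all such $\Gamma$ is the Okounkov body $Q_i\subset[0,\rho]^n$. It is convex of volume $v_i/n!$ \cite{KK,LM}. We will use repeatedly that the number of points of a coset of $\bZ^n$ in a convex subset of $[0,\rho l]^n$ equals its volume up to $O(l^{n-1})$.

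For rational $0\le a<1$ let $\gr^a=\{ew_{F'}\ge a\}/\{ew_{F'}>a\}$. Then
$$\sum_a\dim_k\gr^a=\dim V_l=vl^n/n!+O(l^{n-1}).$$
Taking leading terms along the $S_i$ embeds $\gr^a$ in $\oplus_iG_{i,a}$. Here $i$ runs over the indices with $am_i\in\bZ$, and $G_{i,a}$ is the image of $\gr^a$ in a one-dimensional $k(S_i)$-space. Restricting \eqref{eq:div} to $S_i^\nu$ assigns to each nonzero element of $G_{i,a}$ an effective divisor $\sim_\bQ lD_i$. Two such divisors differ by the divisor of the ratio of the elements. So their values form a set $A_{i,a}\subset lQ_i$, contained in one coset of $\bZ^n$, and
$$\dim G_{i,a}=\#A_{i,a}\le v_il^n/n!+O(l^{n-1}).$$
For each $i$ there are $m_i$ values of $a$. Comparing the sums, we find that every $G_{i,a}$ has dimension $v_il^n/n!+O(l^{n-1})$, and that $\gr^a$ has codimension $O(l^{n-1})$ in $\oplus_iG_{i,a}$. Hence for large $l$ and each such $(i,a)$ there is a form $s_{i,a}$ with
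$$ew_{S_i}(s_{i,a})=a,\qquad ew_{S_j}(s_{i,a})>a\quad(j\ne i).$$
Taking $a=1/m_i$ proves (ii). The forms $s_{i,0}$ show that the $Z_i$ are distinct. Moreover, $\cO_{\cY,Z_i}$ contains a uniformizer of $\cO_{S_i}$, namely $s_{i,1/m_i}/s_{i,0}$, or $\pi'$ if $m_i=1$.

Let $A=A_{i,0}$. For large $l$ it meets its translate by each coordinate vector, since otherwise $2\#A\le v_il^n/n!+O(l^{n-1})$. So $A-A$ generates $\bZ^n$. By Khovanskii's theorem (see \cite{KK}), the $j$-fold sum of $A$ then has asymptotically $j^n\operatorname{vol}(\operatorname{conv}A)$ elements. This number is a lower bound for the Hilbert function of $Z_i$. Thus $\dim Z_i=n$ and
$$\deg Z_i\ge n!\operatorname{vol}(\operatorname{conv}A)\ge v_il^n-O(l^{n-1}).$$

The cycle $\cY_0$ has degree $vl^n=\sum m_iv_il^n$. The coefficient of $Z_i$ in it is $\sum m_E[k(E):k(Z_i)]$, summed over the divisors $E$ above $Z_i$ in the normalization of $\cY$. One of these is $S_i$. So for large $l$ the coefficient equals $m_i$, and the remaining components of $\cY_0$ have degree $O(l^{n-1})$. It follows that $\cO_{S_i}$ is the normalization of $\cO_{\cY,Z_i}$ and has the same residue field. As the smaller ring contains a uniformizer, the two are equal by Nakayama's lemma.
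\end{proof}

We fix this $l$. The norms $w_{F'}$ will now be compared with a family of norms that depends on finitely many parameters.

\begin{saynum}
A {\em projection} is a tuple $t=(t_0,\dots,t_{n+1})$ in $V_l\otimes\bar F$ with three properties: $t_0,\dots,t_n$ have no common zero, the functions $z_j=t_j/t_0$, $1\le j\le n$, form a separating transcendence basis, and $y=t_{n+1}/t_0$ generates $\bar F(X)$ over $\bar F(z)$. The monic minimal polynomial $P\in\bar F[z][T]$ of $y$ has degree $vl^n$ in $T$. We call $t$ {\em integral} if all coefficients of $P$ have $\nu\ge0$.

Put $\eta=dz_1\wedge\dots\wedge dz_n/P'(y)$. Write
$$s=\sum_{j<vl^n}b_j(s)\,y^j\eta^{l},\quad b_j(s)\in\bar F(z),\qquad\text{and set}\quad w_t(s)=\min_j\nu(b_j(s)),$$
where $\nu$ is extended as the Gauss valuation. Suppose that $t$ is integral and defined over $F'$, and let $\cA=R'[z]_{(\pi')}[y]$. Then $\omega_{\cA/R'}=\cA\eta$. On $V_l\otimes F'$ the norm $w_t$ has values in $\frac1e\bZ$, and $w_t(s)\ge0$ means that $s\in\cA\eta^l$.

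Fix a basis of $V_l$ over $F$, with respect to which determinants are taken. The {\em height} of a norm $w$ on $V_l\otimes F'$ is
$$h(w)=\max\Big(\sum_j w(s_j)-\nu(\det(s_j))\Big),$$
the maximum being over all bases $(s_j)$. It is attained exactly at the orthogonal bases. So $w\le w'$ implies $h(w)\le h(w')$, with equality only for $w=w'$. Extension of scalars preserves the height. In particular $h(w_t)$ does not depend on $F'$.
\end{saynum}

\begin{lem}\label{lem:compare}\leavevmode
\begin{enumerate}
\item $w_t\ge w_{F'}$ for every integral projection $t$ over $F'$.
\item $w_t\le w_{F'}+l/e$ for some integral projection $t$ over $F'$.
\item If $F''=F'(\pi'^{1/b})$ and $p\nmid b$, then $h(w_{F''})\le h(w_{F'})$.
\item The heights $h(w_{F'})$ are bounded from below.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Scale $s$ so that $-1/e<w_{F'}(s)\le0$. For every vertical $E$ we get $\ord_Es\ge(l-1)(m_E-1)\ge0$. The dualizing module of the normalization of $\cA$ is $\mathfrak c\eta$, where $\mathfrak c\subset\cA$ is the conductor. Hence $s\in\mathfrak c^l\eta^l\subset\cA\eta^l$, and $w_t(s)\ge0$.

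(ii) By Lemma \ref{lem:l}, $\cY$ is regular at a general point $\xi_i$ of $Z_i$. So $\cY_0$ has embedding dimension at most $n+1$ there. Choose $t_0,\dots,t_{n+1}\in\Lambda$ general modulo $\pi'$. Then $\cY\to\bP^n_{R'}$ is finite, and $\cY\to\bP^{n+1}_{R'}$ has the reduced point $\xi_i$ as a whole fiber. The latter map is thus a closed immersion over a neighborhood of the image of $\xi_i$. Residue classes are Zariski dense, so we can also make the $z_j$ separating. Then $t$ is an integral projection and each $\cO_{S_i}$ is a localization of $\cA$. If $w_t(s)=0$, then $\ord_{S_i}s\ge0$ for all $i$, whence $w_{F'}(s)\ge-l/e$.

(iii) Let $E''$ be a vertical divisor over $F''$ lying above $E$, with ramification index $r$. Then $bm_{E''}=rm_E$. For $s\in V_l\otimes F'$ the tame Hurwitz formula gives
$$\ord_{E''}s+l(b-1)m_{E''}+l=r(\ord_Es+l),$$
that is, $w_{E''}(s)=w_E(s)$. So $w_{F''}\le w_{F'}$ on $V_l\otimes F'$. The norm $w_{F''}$ is invariant under the Galois group $\mu_b$, whose order is a unit. Hence the eigenspaces $\pi'^{j/b}V_l\otimes F'$ are orthogonal for it. Therefore $w_{F''}$ is at most the scalar extension of $w_{F'}$.

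(iv) It suffices to bound $w_E(s)$ from below for a fixed $s\in V_l$. On the log resolution $s$ has logarithmic poles. Cover the resolution by finitely many open sets $\{f_a\ne0\}$, with the $f_a$ sections of one ample sheaf, on which
$$s=g_a\,(d\log u_{a1}\wedge\dots\wedge d\log u_{an})^l$$
with $g_a$ regular. Given $E$, choose $a$ so that all $f_{a'}/f_a$ lie in $\cO_E$. Since $g_a$ is integral over the ring generated by $F$ and these ratios, $\ord_Eg_a\ge-\gamma em_E$ for a constant $\gamma$. The natural map $\Omega^n_{\cO_E/R'}\to\omega_{\cO_E/R'}$ shows that a wedge product of $n$ forms $d\log u$ has at most a simple pole along $E$. Thus $w_E(s)\ge-\gamma-l$.
\end{proof}

\begin{lem}\label{lem:min}
The function $h(w_t)$ attains its minimum on the set of integral projections over $\bar F$.
\end{lem}

\begin{proof}
Projections form a constructible subset of an affine space. Write the $b_j(s)$, for $s$ in the fixed basis, as polynomials in $z$ divided by a common denominator $g$. The coefficients of the numerators form a matrix of rank $\dim V_l$, and
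$$h(w_t)=\min\nu(\text{maximal minors})-\dim V_l\cdot\nu(g).$$
Do this at a generic point of the set of projections, spread out, and use Noetherian induction. We obtain finitely many irreducible strata on each of which the minors and the coefficients of $g$ and $P$ are regular functions of $t$. We may assume that each of them is either zero or invertible.

On one stratum $T$, the invertible ones define a morphism $\phi:T\to\mathbb G_m^r$. The height is a continuous rational piecewise linear function of $\nu(\phi(t))\in\bQ^r$, and integrality is a closed polyhedral condition on this vector.

For an irreducible closed subvariety $W\subset\mathbb G_m^r$, the set $\nu(W(\bar F))$ consists of the rational points of a finite union of closed rational polyhedra, and each nonempty fiber of $\nu$ is Zariski dense in $W$ \cite{BG,Pa}. The set $\phi(T)$ contains a dense open subset of its closure, so $\nu(\phi(T(\bar F)))$ has this form too. By Lemma \ref{lem:compare}(i) and (iv), the height is bounded below on integral projections. A rational linear function bounded below on a closed rational polyhedron attains its minimum at a rational point.
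\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
Let $t$ be an integral projection of minimal height. It is defined over a finite extension $F_0$. Let $F'\supset F_0$ be finite, and let $F''=F'(\pi'^{1/b})$ with $p\nmid b$. By minimality, Lemma \ref{lem:compare}(ii) for $F''$, and Lemma \ref{lem:compare}(iii),
$$h(w_t)\le h(w_{F''})+\frac{l\dim V_l}{eb}\le h(w_{F'})+\frac{l\dim V_l}{eb}.$$
Letting $b\to\infty$ gives $h(w_t)\le h(w_{F'})$. But $w_t\ge w_{F'}$, so $w_{F'}=w_t$. In particular $w_{F'}$ has values in $\frac1e\bZ$. By Lemma \ref{lem:l}(ii), the central fiber of the model $\cX_{F'}$ is reduced.

The norm $w_t$ commutes with extension of scalars. Hence $\cY_{F'}=\cY_{F_0}\otimes R'$, and this scheme has the same central fiber as $\cY_{F_0}$. The scheme $\cX_{F_0}\otimes R'$ is normal, because its generic fiber is normal and its central fiber is reduced. By Lemma \ref{lem:l}(i) it is isomorphic to $\cX_{F'}$ in codimension $1$. On both, the relative canonical divisor plus $\cB$ is ample. So they are the $\operatorname{Proj}$ of the same ring, and $\cX_{F'}=\cX_{F_0}\otimes R'$.
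\end{proof}

\begin{thebibliography}{BMP+23}

\bibitem[Ale94]{Al94} V.~Alexeev, {\em Boundedness and $K^2$ for log surfaces}, Int. J. Math. {\bf 5} (1994), 779--810.

\bibitem[Ale96]{Al96} V.~Alexeev, {\em Log canonical singularities and complete moduli of stable pairs}, arXiv preprint (August 1996).

\bibitem[ABP23]{ABP} E.~Arvidsson, F.~Bernasconi and Zs.~Patakfalvi, {\em On the properness of the moduli space of stable surfaces over $\bZ[1/30]$}, arXiv:2302.05651.

\bibitem[BG84]{BG} R.~Bieri and J.~Groves, {\em The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. {\bf 347} (1984), 168--195.

\bibitem[BMP+23]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, {\em Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES {\bf 138} (2023).

\bibitem[Chu24]{Ch} T.-H.~Chung, {\em Stable reduction via the log canonical model}, arXiv:2411.17909.

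\bibitem[DF15]{DF} G.~Di~Cerbo and A.~Fanelli, {\em Effective Matsusaka's theorem for surfaces in characteristic $p$}, Algebra Number Theory {\bf 9} (2015), 1453--1475.

\bibitem[EKL95]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, {\em Local positivity of ample line bundles}, J. Diff. Geom. {\bf 42} (1995), 193--219.

\bibitem[Fuj83]{Fu} T.~Fujita, {\em Vanishing theorems for semipositive line bundles}, Lecture Notes in Math., vol. 1016, Springer, 1983, pp. 519--528.

\bibitem[Gro61]{Gr} A.~Grothendieck, {\em Les sch\'emas de Hilbert}, S\'eminaire Bourbaki, exp. 221 (1961).

\bibitem[HK16]{HK} C.~Hacon and S.~Kov\'acs, {\em On the boundedness of SLC surfaces of general type}, arXiv:1603.04894.

\bibitem[HMX18]{HMX} C.~Hacon, J.~McKernan and C.~Xu, {\em Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. {\bf 20} (2018), 865--901.

\bibitem[KK12]{KK} K.~Kaveh and A.~Khovanskii, {\em Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. {\bf 176} (2012), 925--978.

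\bibitem[KeM97]{KM} S.~Keel and S.~Mori, {\em Quotients by groupoids}, Ann. of Math. {\bf 145} (1997), 193--213.

\bibitem[Kol85]{Ko85} J.~Koll\'ar, {\em Toward moduli of singular varieties}, Compositio Math. {\bf 56} (1985), 369--398.

\bibitem[Kol23a]{Ko22} J.~Koll\'ar, {\em Families of stable 3-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique {\bf 7} (2023).

\bibitem[Kol23b]{Ko23} J.~Koll\'ar, {\em Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[KoM83]{KoM} J.~Koll\'ar and T.~Matsusaka, {\em Riemann--Roch type inequalities}, Amer. J. Math. {\bf 105} (1983), 229--252.

\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, {\em Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.

\bibitem[Mat72]{Ma} T.~Matsusaka, {\em Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. {\bf 94} (1972), 1027--1077.

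\bibitem[MM86]{MM} Y.~Miyaoka and S.~Mori, {\em A numerical criterion for uniruledness}, Ann. of Math. {\bf 124} (1986), 65--69.

\bibitem[MN15]{MN} M.~Musta\c t\u a and J.~Nicaise, {\em Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. {\bf 2} (2015), 365--404.

\bibitem[MS14]{MS} M.~Musta\c t\u a and K.~Schwede, {\em A Frobenius variant of Seshadri constants}, Math. Ann. {\bf 358} (2014), 861--878.

\bibitem[Pay09]{Pa} S.~Payne, {\em Fibers of tropicalization}, Math. Z. {\bf 262} (2009), 301--311; erratum, {\bf 272} (2012).

\bibitem[Siu93]{Siu} Y.-T.~Siu, {\em An effective Matsusaka big theorem}, Ann. Inst. Fourier {\bf 43} (1993), 1387--1405.

\bibitem[Tak07]{Ta} S.~Takagi, {\em Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. {\bf 47} (2007), 179--202.

\bibitem[WX14]{WX} X.~Wang and C.~Xu, {\em Nonexistence of asymptotic GIT compactification}, Duke Math. J. {\bf 163} (2014), 2217--2241.

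\end{thebibliography}
\end{document}
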